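\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem*{ThA}{Theorem A}
\newtheorem*{ThB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{erem}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\pa}{par}
\def\Mk{\Bbbk}
\def\bA{\mathbf A} \def\bB{\mathbf B} \def\bC{\mathbf C}
\def\bE{\mathbf E} \def\bF{\mathbf F} \def\bJ{\mathbf J}
\def\bM{\mathbf M} \def\bR{\mathbf R} \def\bS{\mathbf S}
\def\gA{\mathfrak a} \def\gB{\mathfrak b} \def\gC{\mathfrak c}
\def\gG{\mathfrak g} \def\gM{\mathfrak m}
\def\kZ{\mathcal Z} \def\kR{\mathcal R}
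\def\al{\alpha} \def\be{\beta} \def\ga{\gamma} \def\la{\lambda}
\def\eps{\varepsilon} \def\om{\omega} \def\dd{\partial}

\begin{document}
\title{Finite determinacy of tame and wild representation type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 16G60; secondary: 16G20, 16G30, 15A21}

\begin{abstract}
We prove that a complete algebra with $n$ simple modules over an algebraically closed field is tame if and only if its quotient by the $700n$-th power of the radical is tame. We also bound the Cartan invariants of all minimal wild algebras by an absolute constant.
\end{abstract}
\maketitle

\section*{Introduction}

The ground field $\Mk$ is algebraically closed, of any characteristic. By a \emph{complete algebra} we mean a quotient $\bA$ of the completed path algebra of a finite quiver by a closed ideal contained in the square of the arrow ideal. Every basic finite dimensional algebra is of this form. We write $\bJ$ for the radical and $e_1,\dots,e_n$ for the idempotents of the vertices.

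By Drozd's theorem \cite{d0}, a finite dimensional algebra is either tame or wild; we count finite type as tame. A complete algebra is tame if all its quotients $\bA/\bJ^r$ are tame, and wild otherwise (cf.\ \cite{io}). A wild algebra is \emph{minimal wild} if all its proper quotients are tame. Such an algebra is finite dimensional, and every wild algebra has a minimal wild quotient. So to recognize the tame algebras one has to know the minimal wild ones.

The representation type is known for local algebras \cite{r}, for finite dimensional two-point algebras \cite{hm,han}, for pure noetherian algebras \cite{d1} and for strongly simply connected algebras \cite{bps}. Bekkert, Drozd and Futorny \cite{bdf} found the derived type of the complete local and two-point algebras. They pointed out that the ordinary type of infinite dimensional two-point algebras had been determined only in the pure noetherian case.

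In the known lists the minimal wild algebras are small, although tame algebras may have arbitrarily long nonzero cycles. This was found case by case, and there are no complete lists for three or more vertices. It is not even clear that the classification problem is a bounded one. A priori there could be wild algebras with three vertices whose quotients $\bA/\bJ^r$ stay tame up to larger and larger values of $r$. We show that this does not happen, for any number of vertices.

\begin{ThA}
Let $\bA$ be a complete algebra with $n$ vertices, and let $\gC$ be the closed ideal generated by the subspaces $(e_i\bJ e_i)^{700}$, $1\le i\le n$. The following conditions are equivalent:

\medskip
(i) $\bA$ is tame.

\medskip
(ii) $\bA/\bJ^{700n}$ is tame.

\medskip
(iii) $\bA/\gC$ is tame.
\end{ThA}

\begin{ThB}
Let $\bB$ be a minimal wild algebra with $n$ vertices. Then

\medskip
\noindent(1) $(e_i\bJ e_i)^{700}=0$ for every $i$.

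\medskip
\noindent(2) $\dim e_i\bB e_j\le 2800$ for all $i,j$.

\medskip
\noindent(3) $\bJ^{700n}=0$ and $\dim\bB\le 2800\,n^2$.
\end{ThB}

\begin{erem}
\begin{itemize}
\item By Theorem A, adding combinations of paths of length at least $700n$ to the defining relations never changes the representation type. For each $n$, the problem of the type of infinite dimensional algebras is thus a problem about algebras of bounded dimension. For $n=2$ the latter is solved in \cite{han}.
\item For $n\le2$, much smaller bounds can be read off from the lists in \cite{r,han}. To our knowledge, no bound was known for any $n\ge3$.
\item The constants are not optimal. We do not know whether $700n$ in condition (ii) can be replaced by a number independent of $n$.
\end{itemize}
\end{erem}

The main step is Theorem~\ref{tail}: if an algebra is tame down to a fixed depth along a long cycle, it stays tame however the cycle continues or ends. The algebra need not be graded, so the degeneration theorems of Geiss \cite{ge} and Crawley-Boevey \cite{cb} do not apply directly. We use their idea, but degenerate only the deep part of the matrix problem. The structure that makes this possible comes from Proposition~\ref{chain}. It is a bounded-depth form of Drozd's theorem that tame orders are nodal \cite{d1}, and the pattern in it is the one familiar from clans \cite{cb2}.

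Section~\ref{s1} collects the facts on numbers of parameters that we need. Section~\ref{s2} treats a matrix problem over $\Mk[[t]]$. In Section~\ref{s3} we introduce algebras with a tail and prove Theorem~\ref{tail}. Theorems A and B are proved in Section~\ref{s4}.

\section{Representation type and numbers of parameters}\label{s1}

Let $\bE$ be a finite dimensional algebra and $W$ a finite dimensional $\bE$-bimodule. The unit group $G$ of $\bE$ acts on $W$ by conjugation. Write $[e,w]=ew-we$. The stabilizer of $w$ is open in the linear space $\{e\mid [e,w]=0\}$, so the tangent space to the orbit $Gw$ at $w$ is $[\bE,w]$. All actions below are of this kind, possibly restricted to a stable affine subspace. Infinite dimensional algebras will always act through finite dimensional quotients.

If $G$ acts on a variety $Z$, let $Z_r$ be the set of points whose orbits have dimension $r$. The \emph{number of parameters} is
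\[
\pa(G,Z)=\max_r\,(\dim Z_r-r).
\]
It is at least $\dim Z-\dim G$, and it does not change under extension of the ground field.

Fix an algebraically closed field $K\supset\Mk$ of infinite transcendence degree. Then $\pa(G,Z)\le l$ if and only if every point of $Z(K)$ is conjugate to a point defined over a subfield of transcendence degree at most $l$ over $\Mk$. Indeed, let $Z'$ be the smallest closed $G$-stable $\Mk$-subvariety containing $z\in Z(K)$. The least transcendence degree of a conjugate of $z$ is $\dim Z'-\dim Gz$.

The second part of the next lemma is Richardson's tangent space argument \cite{ri}.

\begin{lemma}\label{compare}
Let $Z$ be an affine subspace of $W$.

(1) Let $G'$ act on $Z'$, and let $\varphi:Z\to Z'$ be a surjective morphism that takes $G$-conjugate points to $G'$-conjugate points. Then $\pa(G',Z')\le\pa(G,W)$.

(2) Let $G'$ act on $Z$, and suppose that $T_z(Gz)\cap T_zZ\subseteq T_z(G'z)$ for all $z\in Z$. Then $\pa(G',Z)\le\pa(G,W)$.
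\end{lemma}

\begin{proof}
The hypotheses persist over $K$. A point $z\in Z(K)$ is $G$-conjugate to a point $w$ defined over an algebraically closed field $\Mk_1$ of transcendence degree at most $l=\pa(G,W)$.

(1) The nonempty $\Mk_1$-variety $Gw\cap Z$ has a $\Mk_1$-point $z_1$, and $\varphi(z)$ is conjugate to $\varphi(z_1)$.

(2) Take for $z$ a generic point of a component of $Z_r$, the stratum being taken for $G'$. It lies on the $\Mk_1$-variety $Gw\cap Z_r$, whose tangent spaces have dimension at most $r$. So the component has dimension at most $l+r$.
\end{proof}

In particular, the following \emph{reductions} do not increase the number of parameters:
\begin{itemize}
\item passing to a subquotient of $W$;
\item enlarging the algebra that acts on $W$;
\item passing to a corner $(\eps\bE\eps,\eps W\eps)$, where $\eps$ is an idempotent;
\item passing to the components of degree $0$, if $\bE$ and $W$ are graded.
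\end{itemize}
Upper bounds will come from the next lemma.

\begin{lemma}\label{weights}
(1) Let $f\in W$, let $W'\subseteq W$ be a subspace, and put
\begin{align*}
\bE'&=\{e\in\bE\mid [e,f]\in W',\ eW'\subseteq W',\ W'e\subseteq W'\},\\
\kZ&=\{(X,\xi)\in W'\times W'^*\mid \xi([e,f+X])=0\text{ for all }e\in\bE'\}.
\end{align*}
Then $\bE'$ is a subalgebra, and its unit group acts on $f+W'$ with $\dim\kZ-\dim W'$ parameters.

(2) Give nonnegative integer weights to the coordinates of an affine space. Let polynomials $F_i$ vanish on a subvariety $\kZ$, and let all monomials of $F_i$ have weight at most $w_i$. Then $\dim\kZ$ does not exceed the dimension of the zero set of the components of weight $w_i$ of the $F_i$.
\end{lemma}

\begin{proof}
(1) The first assertion follows from $[ee',f]=e[e',f]+[e,f]e'$. The dimension of the fibre of $\kZ$ over $X$ is the codimension of the orbit of $f+X$.

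(2) The weights define a nonnegative filtration of $\Mk[\kZ]$. The associated graded ring has the same Krull dimension, and the components in question vanish in it.
\end{proof}

For a finite dimensional algebra $\bB$ with radical $\bJ$, let $p_\bB(d)$ be the number of parameters for the action $(a,b)\cdot f=afb^{-1}$ of $\GL_d(\bB)\times\GL_d(\bB)$ on $\Mat(d,\bJ)$.

\begin{prop}\label{crit}
$\bB$ is tame if and only if $p_\bB(d)=O(d)$.
\end{prop}

This is the usual geometric criterion \cite{d0,dp,ge}, written for presentations. Modules of dimension $l$ depend on at most $l$ parameters in the tame case, while the number of parameters grows quadratically in the wild case. Two matrices in $\Mat(d,\bJ)$ are conjugate exactly when their cokernels are isomorphic. Every module of dimension $l$ becomes such a cokernel, with $d\le l\dim\bB$, after a projective summand is added.

Let $\bB$ be tame. The reductions above show that every corner $e\bB e$ is tame. They also show that
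\begin{equation}\label{two}
\dim Z\le2
\end{equation}
for every subquotient $Z$ of the bimodule $e_i\bJ e_j$ on which $e_i\bJ e_i$ and $e_j\bJ e_j$ act by zero, since $\Mat(d,Z)$ gives at least $(\dim Z-2)d^2$ parameters.

\section{A matrix problem over power series}\label{s2}

Put $\bS=\Mk[[t]]$ and $\bF=\Mk((t))$. Let $Y,Y'$ be free $\bS$-modules of finite rank, possibly zero. Let $\bE$ be a $\Mk$-subalgebra of $\End_\bS Y\times\End_\bS Y'$ that contains $t^h(\End_\bS Y\times\End_\bS Y')$ for some $h$. The group $\GL_d(\bE)\times\GL_d(\bS)\times\GL_d(\bS)$ acts on the pairs of homomorphisms
\[
X:\bS^d\to Y^d,\qquad X':Y'^d\to\bS^d,\qquad\text{taken modulo }t^{12}.
\]

\begin{defin}
The algebra $\bE$ is \emph{moderate} if the number of parameters of this action is $O(d)$. An \emph{$\bE$-lattice} is an $\bE$-stable full $\bS$-lattice in $\bF Y$ or in $\bF Y'$. It is a \emph{waist} if it is comparable by inclusion with every $\bE$-lattice in the same space.
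\end{defin}

Statements about lattices in a zero space are understood to be empty.

\begin{prop}\label{chain}
Let $\bE$ be moderate. There is a strictly decreasing chain of $\bE$-lattices $L_z$ $(z\in\mathbb Z)$ in $\bF Y$ with $L_{z+p}=tL_z$ and $L_0\supseteq Y\supseteq L_1$, and a similar chain $L'_z$ of period $p'$ in $\bF Y'$, with the following properties.
\begin{itemize}
\item[(a)] Each factor $L_z/L_{z+1}$ or $L'_z/L'_{z+1}$ is simple or is the sum of two non-isomorphic simple modules.
\item[(b)] Taking one period of each chain, a simple module occurs at most twice in total. It occurs only once if it occurs in a non-simple factor.
\item[(c)] $\bE$ contains every pair $(u,u')$ of $\bF$-linear maps such that $uL_z\subseteq L_{z+1}$ and $u'L'_z\subseteq L'_{z+1}$ for all $z$.
\end{itemize}
\end{prop}

\begin{proof}
Consider the pairs of chains as in the first sentence whose factors are all semisimple. Composition series of $Y/tY$ and $Y'/tY'$ give such a pair. Choose one with $p+p'$ minimal.

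Write $\bE=\bE_0\oplus\rad\bE$, where $\bE_0$ is a semisimple subalgebra. Choose $\bE_0$-stable complements $Y_z$ of $L_{z+1}$ in $L_z$ with $Y_{z+p}=tY_z$, and choose $Y'_z$ in the same way. Let $H_l$ be the space of pairs of $\bF$-linear maps that send each $Y_z$ to $Y_{z+l}$ and each $Y'_z$ to $Y'_{z+l}$. Then $\rad\bE\subseteq H_{\ge1}=\prod_{l\ge1}H_l$. Let $\bE_1$ be the image of $\rad\bE$ in $H_1$. The graded algebra $\tilde\bE=\bE_0\oplus\bE_1\oplus H_{\ge2}$ contains $\bE$.

Let $S_i$ be the simple $\bE$-modules and $\eps_i\in\bE_0$ corresponding primitive idempotents. For every pair $x=(i,s)$ with $s\in\{0,1,2\}$, choose a vector space $D_x$ whose dimension $d_x$ is divisible by $9$. Put
\[
N_z=\bigoplus_{(i,s)}D_{(i,s)}\otimes\eps_iY_{z+s},\qquad
\bE^\sharp=\bigoplus_{i,\,j,\ s\le s'}\Hom(D_{(i,s)},D_{(j,s')})\otimes\eps_j\tilde\bE_{s'-s}\eps_i .
\]
Define $N'_z$ likewise from $Y'$, and put $v_z=\dim N_z$, $v'_z=\dim N'_z$.

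We apply the reductions of Section~\ref{s1}. Pass to the subquotient in which $X$ takes values in $L_1/L_{12p}$, and to the dual subquotient for $X'$. Enlarge $\bE$ to $\tilde\bE$. Take the corner in which $\eps_i$ has the graded multiplicity space $\bigoplus_sD_{(i,s)}$. The degree $0$ part of the resulting matrix algebra over $\tilde\bE$ is $\bE^\sharp$.

As the source of $X$, take a graded free $\bS$-module, with $\deg t=p$, that has $v_z/9$ generators in each degree $z=1,\dots,9p$. A map of degree $0$ sends these generators to $N_z$. Such maps survive in the subquotient, because $9p+2<12p$, and they form a space of dimension $\sum_{z\bmod p}v_z^2$. The degree $0$ endomorphisms of the source form an algebra of dimension $\frac{45}{81}\sum_{z\bmod p}v_z^2$. Treat $X'$ dually. The problem of degree $0$ then has at least
\[
\Delta=\tfrac49\,\Sigma-\dim\bE^\sharp,\qquad\text{where}\quad
\Sigma=\sum_{z\bmod p}v_z^2+\sum_{z\bmod p'}v_z'^{\,2},
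\]
parameters. Here $\Delta$ is a quadratic form in the $d_x$, while the size of the matrices is linear in the $d_x$. Since $\bE$ is moderate, $\Delta\le0$ for all nonnegative values of the $d_x$.

For $x=(i,s)$ and $y=(j,s')$ put $g_{xy}=\dim\eps_jH_{s'-s}\eps_i$. Then $\Sigma=\sum_{x,y}g_{xy}d_xd_y$. The number $g_x=g_{xx}\ge1$ is the sum of the squares of the multiplicities of $S_i$ in the factors, and $g_{xy}^2\le g_xg_y$. For $x\ne y$ with $s\le s'$, let $\mu_{xy}=\mu_{yx}$ be the codimension of $\eps_j\tilde\bE_{s'-s}\eps_i$ in $\eps_jH_{s'-s}\eps_i$. Then
\[
\Delta=\sum_x\Big(\frac{g_x}2-1\Big)d_x^2+\sum_{\{x,y\},\ x\ne y}\mu_{xy}d_xd_y-\frac{\Sigma}{18}.
\]
Call $x$ and $y$ \emph{neighbours} if $\mu_{xy}>0$. We evaluate $\Delta$ at three kinds of vectors.
\begin{itemize}
\item A single nonzero $d_x$ gives $\frac49g_x\le1$. Hence $g_x\le2$.
\item If $x$ has a neighbour $y$ and $g_x=2$, then $(d_x,d_y)=(2,1)$ gives $\Delta\ge-\frac12+2-1>0$. So $g_x=1$ whenever $x$ has a neighbour.
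\item If $x$ has two neighbours $y,y'$, then $(d_x,d_y,d_{y'})=(2,1,1)$ gives $\Delta\ge-3+4-\frac{16}{18}>0$. So $x$ has at most one neighbour.
\end{itemize}
If $S_i$ and $S_j$, $i\ne j$, occur in the same factor, then $(i,s)$ and $(j,s)$ are neighbours for every $s$. This proves (a) and (b).

Suppose that $\eps_j\bE_1\eps_i\ne\eps_jH_1\eps_i$. Then $(i,s)$ and $(j,s+1)$ are neighbours for $s=0,1$. So $i\ne j$, each of $S_i,S_j$ occurs only once, and neither occurs in a non-simple factor. They are therefore consecutive factors, say $S_i=L_z/L_{z+1}$ and $S_j=L_{z+1}/L_{z+2}$, and $\rad\bE$ annihilates $L_z/L_{z+2}$. Deleting the lattices $t^lL_{z+1}$ from the chain contradicts the minimality of $p+p'$.

Thus $\bE_1=H_1$, and $(\rad\bE)^l$ maps onto $H_l=H_1^l$ for every $l\ge1$. Since $\bE\supseteq H_{\ge l}$ for large $l$, we get $\bE\supseteq H_{\ge1}$, which is (c).
\end{proof}

\begin{corol}\label{waist}
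Let $\bE$ be moderate.

(1) Every $\bE$-lattice in $\bF Y$ lies between two consecutive $L_z$. The waists are the $L_z$, and the sum of two incomparable $\bE$-lattices is a waist.

(2) $\bE$ contains $t\End_\bS L\times0$ for every waist $L\subset\bF Y$. It contains $t^2\End_\bS Y\times 0$.

The same holds for $Y'$.
\end{corol}

\begin{proof}
If an $\bE$-lattice lies in $L_z$ but not in $L_{z+1}$, it contains $L_{z+1}$ by (c). Now (1) follows from (a). Part (2) follows from (c), because $Y\subseteq L_0\subseteq t^{-1}Y$.
\end{proof}

The next proof uses the contraction of a spherical subalgebra to one containing a maximal nilpotent subalgebra, as in \cite{vi}.

\begin{lemma}\label{count}
Let $\bE$ be moderate, and let $L\subset\bF Y$ and $L'\subset\bF Y'$ be waists. Put $V=L/tL$ and $V'=L'/tL'$, and let $\bar\bE$ be the image of $\bE$ in $\gG=\End V\times\End V'$. For every $l$, the unit group of $(\bar\bE+t\gG[t])/(t^l)$ acts on $\Hom(V',V)[t]/(t^l)$ with at most $\dim V$ parameters.
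\end{lemma}

\begin{proof}
We first find a Borel subalgebra $\gB\subseteq\gG$ with $\bar\bE+\gB=\gG$. The chains define a parabolic subalgebra of $\gG$, and $\bar\bE$ contains its nilradical by (c). So it suffices to treat $\bE_0$ inside the Levi subalgebra $H_0$. By (a) and (b), this inclusion is a product of inclusions of three kinds:
\begin{gather*}
\End S=\End S,\qquad \End S\subset\End S\times\End S,\\
\End S\times\End S'\subset\End(S\oplus S').
\end{gather*}
In the first case any Borel subalgebra will do, and in the second case a pair of opposite ones. In the third case $\GL(S)\times\GL(S')$ has finitely many orbits on complete flags, by Gabriel's theorem for quivers of type $D$ \cite{ga}. The Borel subalgebra of a flag in the open orbit has the required property.

Choose bases in which $\gB$ consists of the pairs of lower triangular matrices. Let $\kZ$ be the variety of Lemma~\ref{weights}(1) for our action. Give the coefficients of the entry $X_{\al\be}$ the weight $\al+\dim V'-\be$. Give each dual coordinate a large constant minus that weight.

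Every strictly upper triangular matrix unit of $\gG$ belongs to $\bar\bE$ modulo $\gB$. The part of highest weight of the corresponding equation of $\kZ$ is the equation of the matrix unit itself. The equations of the matrix units of $t\gG[t]$ are homogeneous. By Lemma~\ref{weights}, it is enough to bound the number of parameters for the group of pairs of matrices over $\Mk[t]/(t^l)$ that are upper unitriangular modulo $t$.

Given a nonzero matrix $X$, take the last row that contains an entry of minimal valuation, and the first such entry in that row. The group can clear the row and the column of this entry and bring the entry to the form $\la t^j$. Repeating this, we obtain a matrix with at most $\dim V$ nonzero entries, all of this form.
\end{proof}

\section{Algebras with a tail}\label{s3}

\subsection{Tails and their models}\label{s31}

\begin{defin}
Let $\bB$ be a finite dimensional algebra, and let $\bM=\Mat(N,\bS)$ with $N\ge1$. A \emph{tail} of $\bB$ is an ideal $\gA\subseteq\rad\bB$ together with an algebra homomorphism $\rho:\bB\to\bM/t^{300}\bM$ that induces a bijection
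\[
\gA/\gA^{10}\longrightarrow t^{30}\bM/t^{300}\bM .
\]
\end{defin}

Nothing is assumed about $\gA^{10}$. The particular numbers are those that arise in Section~\ref{s4}.

\begin{theorem}\label{tail}
If $\bB$ has a tail $\gA$ and $\bB/\gA^{10}$ is tame, then $\bB$ is tame. More precisely,
\[
p_\bB(d)\le p_{\bB/\gA^{10}}(d)+Nd .
\]
\end{theorem}

We keep these hypotheses for the rest of the section. The \emph{model} of the tail is the semi-perfect algebra
\[
\bC=\{(b,x)\in\bB/\gA^{10}\times\bM\mid\rho(b)\equiv x \bmod t^{300}\}.
\]
The pairs with $b\in\gA/\gA^{10}$ form an ideal in $\rad\bC$, which the second projection identifies with $t^{30}\bM$. So we regard $t^{30}\bM$ as an ideal of $\bC$, and then $\bC/t^{300}\bM=\bB/\gA^{10}$. A \emph{lift} of $a\in\bC$ is an element of $\bB$ with the same image in $\bB/\gA^{10}$.

\begin{lemma}\label{pi}
There is a linear map $\pi:t^{30}\bM\to\gA$ such that $\pi(x)$ is a lift of $x$ and $\pi(t^{30l}\bM)=\gA^l$ for all $l\ge1$. Moreover, let $x\in t^i\bM$ and $x'\in t^{i'}\bM$ with $i,i'\ge30$, and let $\hat a$ be a lift of $a\in\bC$. Then
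\begin{gather*}
\hat a\pi(x)-\pi(ax),\ \ \pi(x)\hat a-\pi(xa)\ \in\ \pi(t^{i+240}\bM),\\
\pi(x)\pi(x')-\pi(xx')\ \in\ \pi(t^{i+i'+180}\bM).
\end{gather*}
\end{lemma}

\begin{proof}
Choose lifts $\pi(x)$ linearly for the polynomial matrices $x$ that involve only the degrees $30,\dots,59$. Put $\theta=\pi(t^{30}\cdot1)$, and extend $\pi$ by the rule $\pi(t^{30}x)=\theta\pi(x)$. This makes sense for power series, because $\gA$ is nilpotent.

We have $\gA^2=\theta\gA+\gA^{10}$, whence $\gA^2=\theta\gA$ and $\gA^{l+1}=\theta^l\gA$. Next, $\gA=\pi(t^{30}\bM)+\theta^9\gA$. Iterating, we get $\gA=\pi(t^{30}\bM)$, and hence the formula for $\gA^l$.

The element $t^{30}$ is central in $\bC$, so $[\theta^l,\bB]\subseteq\gA^{l+9}$. Write $x=t^{30l}x_0$ with $x_0\in t^{30}\bM$ and $30l>i-60$, and write $x'=t^{30l'}x'_0$ in the same way. For $x_0$ and $x'_0$ the three differences lie in $\gA^{10}$. Moving the powers of $\theta$ to the left shows that for $x$ and $x'$ the first two lie in $\gA^{l+10}$ and the third lies in $\gA^{l+l'+10}$.
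\end{proof}

\subsection{Short presentations}\label{s32}

A \emph{presentation} is a radical homomorphism $f:P_1\to P_0$ of finitely generated projective right $\bC$-modules. For a pair $e=(a,b)$ of homomorphisms from the terms of $f$ to those of $g$, put $\dd e=af-gb$. We call $e$ a \emph{morphism} $f\to g$ if $\dd e=0$.

Let $U=\bS^N$ be the left $\bC$-module given by the projection $\bC\to\bM$. A presentation induces a map of free $\bS$-modules $U_1\to U_0$, where $U_i=U_i(f)=P_i\otimes_\bC U$. We denote this map by $f$ as well. Conversely, an $\bS$-linear map between such modules that is divisible by $t^{30}$ comes from a unique homomorphism of projective modules with entries in the ideal $t^{30}\bM$. We identify the two.

Let $T(f)=U_0\cap\bF f(U_1)$, and put
\[
Y(f)=U_0/T(f),\qquad Y'(f)=\ker(U_1\to U_0).
\]
We choose complements to $T(f)$ in $U_0$ and to $Y'(f)$ in $U_1$, compatibly with the direct sums we consider, and identify the first complement with $Y(f)$. We call $f$ \emph{$r$-short} if $t^rT(f)\subseteq f(U_1)$.

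Let $\bE(f)$ be the image of $\End f$ in $\End_\bS Y(f)\times\End_\bS Y'(f)$. It contains all pairs divisible by $t^{30}$: extend them by zero on $T(f)$ and on the complement of $Y'(f)$.

The functor $\Hom_\bC(-,\bC)$ takes presentations to presentations for the opposite algebra, which also has a tail. It interchanges $Y$ with the dual of $Y'$. So each statement below has a dual.

\begin{lemma}\label{correct}
Let $g$ be $r$-short and $l\ge r+30$. Suppose that $X\in t^l\Hom(U_1,U_0)$ maps $Y'(g)$ into $T(g)$. Then $X=\dd(a,b)$, where $a$ and $b$ are divisible by $t^{l-r}$, $a$ vanishes on $Y(g)$, and $b$ takes values in the complement of $Y'(g)$.
\end{lemma}

\begin{proof}
The map $g$ embeds the complement of $Y'(g)$ into $T(g)$, with cokernel annihilated by $t^r$. So the part of $X$ on that complement has the form $ag$, and the part of $X$ on $Y'(g)$ has the form $-gb$.
\end{proof}

\begin{lemma}\label{moderate}
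If $f$ is $210$-short, then $\bE(f)$ is moderate.
\end{lemma}

\begin{proof}
Put $g=f^d\oplus(0\to\bC^d)\oplus(\bC^d\to0)$. In each of the last two summands fix a direct summand $\bS^d$ of $U^d$. A pair $(X,X')$ as in Section~\ref{s2} defines a map $\tilde X:U_1(g)\to U_0(g)$ with two nonzero blocks. The block $X$ goes from the copy of $\bS^d$ in the third summand to $Y(f)^d$. The block $X'$ goes from $Y'(f)^d$ to the copy of $\bS^d$ in the second summand.

The maps $g+t^{240}\tilde X$ form an affine space $Z$ of presentations over the tame algebra $\bC/t^{252}\bM$. Their terms are summands of a free module of rank $O(d)$. By Proposition~\ref{crit} and the reduction to a corner, it remains to check the condition of Lemma~\ref{compare}(2).

Suppose that $[e,g+t^{240}\tilde X]$ is tangent to $Z$, and lift $e$ to $\bC$. Then $\dd e=[e,g]$ lies in $t^{240}\Hom(U_1,U_0)$, and it maps $Y'(g)$ into $T(g)$. By Lemma~\ref{correct}, $e=e_0+(a,b)$, where $e_0\in\End g$, $a\tilde X=0$ and $\tilde Xb=0$. So the tangent vector induces the same map $Y'(g)\to Y(g)$ as $t^{240}[e_0,\tilde X]$. The two blocks of $[e_0,\tilde X]$ that correspond to $X$ and $X'$ have the form
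\[
uX-Xv,\quad v'X'-X'u,\qquad u\in\Mat(d,\bE(f)),\ \ v,v'\in\Mat(d,\bS).
\]
This pair is tangent to the orbit of $(X,X')$, as required.
\end{proof}

The lattice $Y(f)$ need not be a waist. The next lemma replaces it by a waist that is generated by one fixed presentation.

\begin{lemma}\label{omega}
There is $r\in\{0,70,140\}$ for which the following statement and its dual both hold, with $m=r+70$.

There are an $r$-short presentation $\om$ with $Y'(\om)=0$ and an $\bS$-lattice $\Lambda$ with $Y(\om)\subseteq\Lambda\subseteq t^{-1}Y(\om)$ such that:
\begin{itemize}
\item[(a)] $0\to\bC$ is a direct summand of $\om$.
\item[(b)] For every $m$-short $f$, the lattice $L(f)=\sum_{\varphi:\,\om\to f}\varphi(\Lambda)\subset\bF Y(f)$ is a waist of $\bE(f)$.
\item[(c)] For every $m$-short $f$, each $\bS$-linear map $L(f)\to t\Lambda$ is induced by a morphism $f\to\om$.
\end{itemize}
\end{lemma}

\begin{proof}
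Let $\tau$ be the least number for which there is a $\tau$-short $g$ such that $Y(g)$ is not a waist, with $\tau=\infty$ if there is none. Define $\tau'$ dually. One of the three intervals $(r,r+70]$ contains neither $\tau$ nor $\tau'$. Fix this $r$. Property (c) follows from (b) for $f\oplus\om$ and Corollary~\ref{waist}(2). So we need only (a) and (b).

\medskip
{\sc Case 1. } $\tau>m$. Take $\om=(0\to\bC)$ and $\Lambda=U$. Then $L(f)=Y(f)$, which is a waist.

\medskip
{\sc Case 2. } $\tau\le r$. Choose an $r$-short $g$ such that $Y(g)$ is not a waist. By Corollary~\ref{waist}, there is $z$ with $L_z/L_{z+1}=S'\oplus S''$ and $Y(g)/L_{z+1}=S'$. Let $\eps\in\End g$ be a primitive idempotent belonging to $S''$, and let $g''$ be the corresponding summand of $g$. By Proposition~\ref{chain}(b), $Y(g'')$ has rank one and $Y'(g'')=0$. Also $\eps L_z=t^{-1}Y(g'')$. Put
\[
\om=(0\to\bC)\oplus g'',\qquad \Lambda=U\oplus t^{-1}Y(g'').
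\]
Then $L(f)=Y(f)+L''(f)$, where $L''(f)$ is the sum of the images of $t^{-1}Y(g'')$ under the morphisms $g''\to f$.

The image of $L''(g)$ in $L_z/L_{z+1}$ is $S''$, so $Y(g)$ and $L''(g)$ are incomparable. Hence $Y(f\oplus g)$ and $L''(f\oplus g)$ are incomparable $\bE(f\oplus g)$-lattices, and their sum $L(f\oplus g)$ is a waist. Every $\bE(f)$-lattice is the $f$-component of the $\bE(f\oplus g)$-lattice that it generates. So it is comparable with $L(f)$.
\end{proof}

Fix $r$, $m$, $\om$ and $\Lambda$. Note that $m\le210$. We regard $\Lambda$ as a submodule of $\bF U_0(\om)$ by means of the chosen complement. For any presentation $f$ put
\[
\Phi(f)=\sum_{(a,b):\,\om\to f}a(\Lambda)\subset\bF U_0(f).
\]
The dual construction gives a lattice in the dual space of $\bF U_1(f)$. Let $\Psi(f)\subset\bF U_1(f)$ be the lattice dual to it.

\begin{lemma}\label{phi}
(1) $U_0\subseteq\Phi(f)\subseteq t^{-1}U_0$ and $tU_1\subseteq\Psi(f)\subseteq U_1$. Morphisms of presentations respect the lattices $\Phi$ and $\Psi$.

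(2) If $f$ is $m$-short, the image of $\Phi(f)$ in $\bF Y(f)$ and the lattice $\Psi(f)\cap\bF Y'(f)$ are waists of $\bE(f)$.

(3) If $f-g\in t^{r+30}\Hom(U_1,U_0)$, then $\Phi(f)=\Phi(g)$ and $\Psi(f)=\Psi(g)$.
\end{lemma}

\begin{proof}
By duality it is enough to treat $\Phi$. Parts (1) and (2) follow from Lemma~\ref{omega}. For (3), let $(a,b):\om\to f$ be a morphism. Since $\om$ is $r$-short and $Y'(\om)=0$, we have $(f-g)b=a'\om$, where $a'$ is divisible by $t^{30}$ and vanishes on $Y(\om)$. Then $(a-a',b)$ is a morphism $\om\to g$ with the same effect on $\Lambda$.
\end{proof}

We shall use the following consequences of (1) without further comment:
\begin{gather*}
\Hom(U_1,U_0)\subseteq\Hom(\Psi,\Phi)\subseteq t^{-2}\Hom(U_1,U_0),\\
t\End\Phi\subseteq\End U_0,\qquad t\End\Psi\subseteq\End U_1,\qquad t\End U_1\subseteq\End\Psi .
\end{gather*}

\subsection{Proof of Theorem~\ref{tail}}\label{s33}

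Take a $K$-point of $\Mat(d,\rad\bB)$. After conjugation, its image $\bar f$ modulo $\gA^{10}$ is defined over an algebraically closed field $\Mk_1$ of transcendence degree at most $p_{\bB/\gA^{10}}(d)$. The hypotheses of the theorem are preserved when the ground field is extended to $\Mk_1$, so we may rename $\Mk_1$ as $\Mk$. It is then enough to find an affine space that contains all lifts of $\bar f$ to $\bB$ and on which a subgroup of $\GL_d(\bB)\times\GL_d(\bB)$ acts with at most $Nd$ parameters.

\medskip
{\sc Step 1. } \emph{The affine space.}
Choose $f_*\in\Mat(d,\rad\bC)$ with image $\bar f$, and put $\Phi=\Phi(f_*)$, $\Psi=\Psi(f_*)$. Choose bases of $\Psi$ and $\Phi$ in which $f_*:\Psi\to\Phi$ is diagonal, with nonzero entries $t^{r_\ga}$ in positions $(\ga,\ga)$. We write $E_{\al\be}$ for matrix units in these bases. Put
\[
W=t^m\Hom(\Psi,\Phi),\qquad W_j=t^jW,\qquad f=f_*-\sum_{r_\ga\ge m}t^{r_\ga}E_{\ga\ga}.
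\]
The presentation $f$ is $m$-short. By Lemma~\ref{phi}(3), $\Phi(f)=\Phi$ and $\Psi(f)=\Psi$.

The indices $\ga$ with $r_\ga<m$ are called \emph{pivots}, and all other rows and columns are called \emph{free}. The free rows and the free columns give bases of the two waists in Lemma~\ref{phi}(2). A pivot $\ga$ is \emph{low} if $r_\ga\le r+33$. Let $W_j^{\mathrm{low}}$ consist of the matrices in $W_j$ all of whose nonzero entries lie in a low row or in a low column.

Let $\hat f$ be a lift of $f$ and put $\hat W=\pi(W)$, where $\pi$ is applied entrywise. We have $f_*-f\in W$ and $\hat W\supseteq\Mat(d,\gA^{10})$. So $\hat f+\hat W$ contains all lifts of $\bar f$.

\medskip
{\sc Step 2. } \emph{Row operations.}
Let $i\ge1$, and let $\al,\al'$ be rows such that $\al$ is free or $i+r_\al\ge m$. We construct a pair $e=(a,b)$ over $\bC$ that preserves $\Phi$ and $\Psi$ and satisfies
\begin{equation}\label{row1}
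\dd e=t^iE_{\al'\al}f\in W .
\end{equation}
For $i\ge31$ we take $e=(t^iE_{\al'\al},0)$. For $i\le30$ this pair need not be defined over $\bC$. We then construct one such that
\begin{equation}\label{row2}
[e,X]\in t^iE_{\al'\al}X+W_j^{\mathrm{low}}+W_{j+31}\qquad\text{for all }X\in W_j .
\end{equation}

Let $i\le30$. Then $\al$ is not low. Let $f_1$ be obtained from $f$ by deleting all pivots that are not low. We have $f-f_1\in t^{r+32}\Hom(U_1,U_0)$, so $f_1$ has the same lattices $\Phi$ and $\Psi$. The coordinate function $\psi:\Phi\to\bS$ of the row $\al$ vanishes on $T(f_1)$, so it is a function on $L(f_1)$.

Write the basis vector of the row $\al'$ as $\sum_\nu a_\nu(\la_\nu)$, with morphisms $(a_\nu,b_\nu):\om\to f$ and $\la_\nu\in\Lambda$. By Lemma~\ref{omega}(c), there are morphisms $(a'_\nu,b'_\nu):f_1\to\om$ such that
\[
a'_\nu=t^i\la_\nu\otimes\psi+a''_\nu,\qquad a''_\nu\in\Hom(U_0,T(\om)).
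\]
Since $\om$ is $r$-short, $a''_\nu(f-f_1)=\om b''_\nu$ with $b''_\nu$ divisible by $t^{32}$. Therefore
\[
a'_\nu f-\om(b'_\nu+b''_\nu)=a'_\nu(f-f_1)-\om b''_\nu=t^i\la_\nu\otimes\psi f .
\]
Put $a=\sum_\nu a_\nu a'_\nu$ and $b=\sum_\nu b_\nu(b'_\nu+b''_\nu)$. As $fb_\nu=a_\nu\om$, we obtain \eqref{row1}.

The pair $(\sum a_\nu a'_\nu,\sum b_\nu b'_\nu)$ is a morphism $f_1\to f$, so it preserves $\Phi$ and $\Psi$. The remaining term $\sum b_\nu b''_\nu$ lies in $t^{31}\End\Psi$. Hence $e$ preserves both lattices.

The difference $a-t^iE_{\al'\al}=\sum a_\nu a''_\nu$ maps $U_0$ into $t^{-r}f(U_1)$, hence maps $\Phi$ into $t^{-r-2}f(\Psi)$. So its rows that are not low are divisible by $t^{32}$. Each $b'_\nu$ annihilates $Y'(f_1)$, because $Y'(\om)=0$. So the columns of $b$ that are not low are divisible by $t^{31}$. This proves \eqref{row2}.

We call $e$ a \emph{row operation of degree $i$}. The dual construction gives \emph{column operations of degree $i$}. Endomorphisms of $f$ are called \emph{operations of degree $0$}.

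\medskip
{\sc Step 3. } \emph{Lifting the operations to $\bB$.}
Let $e$ be an operation of degree $i$. If $i\le30$, let $\hat e$ be any lift of $e$. If $i\ge31$, put $\hat e=\pi(e)$. We claim that
\begin{equation}\label{lift}
[\hat e,\hat f]\in\pi(\dd e+W_{i+1}),\qquad
[\hat e,\pi(X)]\in\pi([e,X]+W_{j+i+1})\quad(X\in W_j).
\end{equation}
We use Lemma~\ref{pi} and the inequality $m\le210$. For $i\le30$, the first error lies in $\Mat(d,\gA^{10})\subseteq\pi(W_{90})$ and the second in $\pi(W_{j+238})$. For $i\ge31$, the entries of $e$ lie in $t^{i-1}\bM$, so the errors lie in $\pi(W_{i+29})$ and $\pi(W_{j+i+177})$. This proves \eqref{lift}.

The same estimates apply to each component of $\hat e$ separately, so both components preserve $\hat W$. Thus $\hat e$ belongs to the algebra $\bE'$ that Lemma~\ref{weights}(1) attaches to $\hat f+\hat W$. Let $\kZ$ be the variety of that lemma.

Choose $l$ with $\pi(W_l)=0$, and put
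\[
\tilde W=W/W_l,\qquad
\tilde\kZ=\{(X,\xi\circ\pi)\mid X\in\tilde W,\ (\pi X,\xi)\in\kZ\}\subseteq\tilde W\times\tilde W^* .
\]
Then $\dim\tilde\kZ-\dim\tilde W=\dim\kZ-\dim\hat W$. We must show that this number is at most $Nd$.

\medskip
{\sc Step 4. } \emph{Degeneration.}
Let $X^j_{\al\be}$, $0\le j<l$, be the coefficient of $t^{m+j}E_{\al\be}$ in $X\in\tilde W$, and let $\xi^j_{\al\be}$ be the dual coordinates. Fix $v\ge l+31$. Give $X^j_{\al\be}$ the weight $j$. Give $\xi^j_{\al\be}$ the weight $v-j-31$ if $\al$ or $\be$ is low, and the weight $v-j$ otherwise.

By \eqref{row1}, \eqref{row2} and \eqref{lift}, a row operation of degree $i$ gives an equation of $\tilde\kZ$ of the form
\begin{equation}\label{eq}
\xi(t^iE_{\al'\al}f)+\xi(t^iE_{\al'\al}X)+(\text{terms of weight}<v-i)=0 .
\end{equation}
The monomials of the second summand have weight at most $v-i$. Column operations give the dual equations. We now list the leading parts.

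\medskip
\noindent(a) Consider an entry $(\al',\ga)$ whose column $\ga$ is a pivot. Assume that $\ga$ is low or that $\al'$ is not low. For $0\le j<l$, take $\al=\ga$ and $i=m+j-r_\ga$ in \eqref{eq}. The first summand is $\xi^j_{\al'\ga}$. Its weight exceeds $v-i$, since $i-j\ge1$ always and $i-j\ge37$ if $\ga$ is low. So the leading part is $\xi^j_{\al'\ga}$.

The entries not covered in this way, other than those in a free row and a free column, have a pivot row and are covered by the dual argument. Hence the leading parts include all coordinates $\xi^j_{\al\be}$ outside the \emph{free block}, formed by the free rows and the free columns.

\medskip
\noindent(b) Let $\al,\al'$ be free rows and $i\ge1$. The first summand of \eqref{eq} vanishes. Modulo the coordinates found in (a), the part of weight $v-i$ is
\[
\sum_{j}\ \sum_{\be\text{ free}}\xi^{j+i}_{\al'\be}X^j_{\al\be}.
\]
The dual statement holds for free columns.

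\medskip
\noindent(c) Let $e$ be an endomorphism of $f$, and let $\bar e$ be its action on $\Phi/t\Phi$ and $\Psi/t\Psi$. By \eqref{lift}, the corresponding equation has weight at most $v$. Modulo the coordinates found in (a), its part of weight $v$ is $\sum_j\xi^j([\bar e,X^j])$, with $\xi^j$ supported on the free block. Since $e$ preserves $T(f)$ and $Y'(f)$, this expression involves only the free block of $X$ and the action of $e$ on the two waists modulo $t$.

\medskip
The polynomials in (b) and (c) define the variety $\kZ_0$ that Lemma~\ref{weights}(1) attaches to the action in Lemma~\ref{count}, for the algebra $\bE(f)$ and the waists of Lemma~\ref{phi}(2). The space of that action is the free block $\tilde W_{\mathrm{free}}$ of $\tilde W$. By Lemmas~\ref{weights}(2), \ref{moderate} and \ref{count},
\[
\dim\tilde\kZ-\dim\tilde W\le\dim\kZ_0-\dim\tilde W_{\mathrm{free}}\le\operatorname{rank}Y(f)\le Nd .
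\]
This proves the inequality of Theorem~\ref{tail}. By Proposition~\ref{crit}, $\bB$ is tame. \qed

\section{Finite determinacy}\label{s4}

\subsection{Long cycles}\label{s41}

We use one classification result. By Ringel \cite{r} (see also \cite[I.10.10]{er}), the quotients of $\Mk\langle x,y\rangle/(x,y)^3$ by the following ideals are wild:
\begin{equation}\label{ringel}
(yx,\,y^2),\qquad (xy,\,y^2),\qquad (y^2,\,xy-\la yx)\ \ (\la\ne0),\qquad (yx,\,x^2-y^2).
\end{equation}

\begin{lemma}\label{local}
Let $\bR$ be a finite dimensional local algebra with radical $\gM$. Suppose that $\gM^{700}\ne0$ and that $\bR/\gM^{700}$ is tame. Then there is $t\in\gM$ such that $t^{330}\ne0$ and such that, in $\bR/\bR t^{330}\bR$,
\[
t^{329}\ne0\qquad\text{and}\qquad t\gM t\subseteq t^3\Mk[t].
\]
\end{lemma}

\begin{proof}
By \eqref{two}, the spaces $V=\gM/\gM^2$ and $\gM^2/\gM^3$ have dimension at most $2$. If $\dim V=1$, take for $t$ a generator of $\gM$.

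Let $\dim V=2$, and let $\kR\subseteq V^*\otimes V^*$ be the dual of $\gM^2/\gM^3$. The dual of $\gM^3/\gM^4$ lies in $(\kR\otimes V^*)\cap(V^*\otimes\kR)$, and similarly in degree $4$. Both are nonzero. If $\dim\kR=1$, it follows that $\kR$ is spanned by a square $p\otimes p$.

Let $\dim\kR=2$. Suppose that the line $\mathbb P(\kR)$ lies on the quadric of tensors of rank one or is tangent to it. Then $\bR/\gM^3$ is one of the wild algebras \eqref{ringel}, which is impossible. So $\kR$ is spanned by $p_1\otimes q_1$ and $p_2\otimes q_2$, where $p_1,p_2$ and $q_1,q_2$ are bases of $V^*$. Since $\gM^4\ne0$, either $q_i\in\Mk p_i$ for some $i$, or $q_1\in\Mk p_2$ and $q_2\in\Mk p_1$.

Thus $\gM$ has generators $x,y$ as in one of the following two cases.

\medskip
{\sc Case 1. } $xy\in\gM^3$ and $yx-\ga y^2\in\gM^3$ for some $\ga\in\Mk$.

Then $\gM^l/\gM^{l+1}$ is spanned by $x^l$ and $y^l$. If $\ga\ne0$, then $y^3\in\gM^4$. If $\ga=0$, the roles of $x$ and $y$ are symmetric. So we may assume that $x^{700}\notin\gM^{701}$.

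Suppose that $xy\equiv\al x^l+\be y^l\bmod\gM^{l+1}$ with $l\ge3$. Replacing $x$ by $x-\be y^{l-1}$ and $y$ by $y-\al x^{l-1}$ puts $xy$ in $\gM^{l+1}$. Repeating this, we reach $xy=0$. Then $x\gM=x^2\Mk[x]$, and we take $t=x$.

\medskip
{\sc Case 2. } $x^2,y^2\in\gM^3$.

Then $\gM^l/\gM^{l+1}$ is spanned by the two alternating words of length $l$. A linear relation between them, multiplied by $x$ or $y$, kills one word of length $l+1$, and hence both words of length $l+2$. So the two words are independent for $l\le698$.

Suppose that $x^2\in\gM^l$ with $3\le l\le697$. Its class $u\in\gM^l/\gM^{l+1}$ commutes with $x$. So $u$ is a multiple of $(xy)^{l/2}+(yx)^{l/2}$ if $l$ is even, and a multiple of $(xy)^{(l-1)/2}x$ if $l$ is odd. In both cases $u=xw+wx$ for some $w\in\gM^{l-1}$. Replacing $x$ by $x-w$ puts $x^2$ in $\gM^{l+1}$. The same argument applies to $y$, so we reach $x^2,y^2\in\gM^{698}$.

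Take $t=xy$. Then $\gM^{661}\subseteq\bR t^{330}\bR\subseteq\gM^{660}$. So $x^2=y^2=0$ in $\bR/\bR t^{330}\bR$, and the assertions follow.
\end{proof}

\begin{prop}\label{cycles}
Let $\bB$ be a minimal wild algebra and $e$ the idempotent of a vertex. Then $(e\bJ e)^{700}=0$.
\end{prop}

\begin{proof}
Put $\bR=e\bB e$ and $\gM=e\bJ e$, and suppose that $\gM^{700}\ne0$. We shall construct a tail $\gA$ with $\gA^{10}\ne0$. Then $\bB/\gA^{10}$ is tame, and Theorem~\ref{tail} gives a contradiction.

The algebra $\bR/\gM^{700}$ is a corner of a proper quotient of $\bB$, so it is tame. Choose $t$ as in Lemma~\ref{local}. The proper quotient $\bar\bB=\bB/\bB t^{330}\bB$ is tame. The left ideal $Z=\bar\bB t^2$ is a right $\bS$-module, and the left action of $\bar\bB$ on it is $\bS$-linear.

\medskip
{\sc Step 1. } \emph{The group $\GL_d(\bar\bB)\times\GL_d(\bS)$ acts on $\Mat(d,Z)$ with $O(d)$ parameters.}

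Let $X,X'\in\Mat(d,\bar\bB t)$, and let $X'=aXb$ with $a,b\in\GL_d(\bar\bB)$. By Lemma~\ref{local}, $tbt=t^2b'$ for a matrix $b'$ over $\Mk[t]$ whose constant term is $ebe$ modulo $\gM$. So $b'\in\GL_d(\bS)$ and $X't=a(Xt)b'$. Now apply Lemma~\ref{compare}(1) to the map $X\mapsto Xt$.

\medskip
{\sc Step 2. } \emph{The homomorphism $\rho$.}

Decompose $Z$ into cyclic $\bS$-modules. The greatest length of a summand is $328$. Let $Z_2$ be a summand of that length, and suppose that there is a summand $Z_1$ of length between $12$ and $316$. In the action of Step 1, enlarge $\bar\bB$ to $\End_\bS Z$, pass to the corner $Z_1\oplus Z_2$, and reduce modulo $t^{12}$. Every homomorphism $Z_1\to Z_2$ has image in $Z_2t^{12}$. So the algebra of the matrices in $\Mat(2,\bS)$ that are triangular modulo $t^{12}$ is moderate, with $Y=\bS^2$ and $Y'=0$. This contradicts Corollary~\ref{waist}(2).

Thus every summand of $Z$ has length at most $11$ or at least $317$. Put $U=Zt^{12}=\bar\bB t^{14}$. Then $U/Ut^{302}$ is a free $\bS/t^{302}\bS$-module of some rank $N\ge1$. Choose generators $u_1,\dots,u_N$ of $U$ over $\bS$. The left action gives a homomorphism
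\[
\rho:\bB\to\bM/t^{302}\bM,\qquad \bM=\Mat(N,\bS).
\]
Since $U/Ut^{12}$ is a subquotient of $Z$, Step 1 shows that the preimage of $\rho(\bB)$ in $\bM$ is moderate. So it contains $t^2\bM$, by Corollary~\ref{waist}(2).

The same arguments apply to the right ideal $V=t^{14}\bar\bB$. Let $v_1,\dots,v_{N'}$ be a minimal set of generators of $V$ over $\bS$.

\medskip
{\sc Step 3. } \emph{The ideal $\gA$.}

By Lemma~\ref{local}, $VU=t^{14}\bar\bB t^{14}=t^{28}\Mk[t]$. Let $\Gamma=(v_\be u_\al)$ be the matrix of this pairing modulo $t^{302}$. The functionals $u\mapsto vu$ on $U/Ut^{302}$, for $v\in V$, form a right $\rho(\bB)$-module. One of them takes the value $t^{28}$. As $\rho(\bB)$ contains the image of $t^2\bM$, every functional divisible by $t^{30}$ is of this form. So $\Gamma'\Gamma=t^{30}\cdot1_N$ for some matrix $\Gamma'$, and $N'\ge N$. By symmetry $N'=N$. Hence $\Gamma$ is a square matrix whose elementary divisors divide $t^{30}$.

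Put $\gB=\bB t^{28}\bB$. Its image in $\bar\bB$ is $UV$. Every element of $UV$ has the form $\sum u_\al X_{\al\be}v_\be$ with $X\in\bM$, and $\rho$ takes this element to $X\Gamma$. Therefore $\rho(\gB)\supseteq t^{30}\bM/t^{302}\bM$. If $X\Gamma=0$, then $X$ is divisible by $t^{272}$. Therefore
\[
\gB\cap\ker\rho\subseteq\bB t^{300}\bB .
\]

Let $\gA$ be the ideal of those elements of $\gB$ whose images under $\rho$ are divisible by $t^{30}$. Then $\rho(\gA)=t^{30}\bM/t^{302}\bM$. The entries of $\Gamma$ are divisible by $t^{28}$, so the element $t^{30}=t^{14}\cdot t^2\cdot t^{14}$ of $\bB$ belongs to $\gA$. Hence $0\ne t^{300}\in\gA^{10}$ and $\gA\cap\ker\rho\subseteq\gA^{10}$. Finally, $\rho(\gA^{10})=t^{300}\bM/t^{302}\bM$. So $\rho$ induces a bijection $\gA/\gA^{10}\to t^{30}\bM/t^{300}\bM$, and $\gA$ is the required tail.
\end{proof}

\subsection{Proof of Theorem A}\label{s42}

\begin{proof}
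A path of length $700n$ visits some vertex $i$ at least $701$ times, so it has a subpath in $(e_i\bJ e_i)^{700}$. Hence $\bJ^{700n}\subseteq\gC$. Quotients of tame algebras are tame, which gives $(i)\Rightarrow(ii)\Rightarrow(iii)$.

\medskip
\noindent$(iii)\Rightarrow(i).$ Suppose that $\bA$ is wild. Choose a wild finite dimensional quotient $\bB$ of least dimension. It is minimal wild. Each $e_i$ maps to zero or to the idempotent of a vertex of $\bB$. By Proposition~\ref{cycles}, $\gC$ maps to zero in $\bB$. So $\bA/\gC$ has the wild quotient $\bB$ and is itself wild.
\end{proof}

\subsection{Proof of Theorem B}\label{s43}

\begin{proof}
(1) This is Proposition~\ref{cycles}.

\medskip
\noindent(2) Put $\gM_i=e_i\bJ e_i$ and
\[
Z_l=\sum_{a+b=l}\gM_i^a\,(e_i\bJ e_j)\,\gM_j^b .
\]
Then $Z_0=e_i\bJ e_j$, and $Z_{1399}=0$ by (1). The last nonzero power of $\bJ$ contains a one-dimensional ideal of $\bB$, and the quotient by this ideal is tame. By \eqref{two}, each of the $1399$ factors of the induced filtration in that quotient has dimension at most $2$. So $\dim e_i\bJ e_j\le2\cdot1399+1$, and $\dim e_i\bB e_j\le2800$.

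\medskip
\noindent(3) The first assertion follows from (1) and the inclusion $\bJ^{700n}\subseteq\gC$. The second follows from (2).
\end{proof}

\end{document}
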